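\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\alg}{{\mathrm{alg}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
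\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Zero-cycles on degree 2 K3 surfaces over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the K3 surfaces $w^2=\lambda f(x,y,z)$ over a global field of characteristic $p\geq7$. For $f$ in a dense open set of sextics, and for all but finitely many square classes $\lambda$, we prove that the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree 1. The result is unconditional and allows arbitrary bad reduction. It follows from the integral Tate conjecture for 1-cycles on a model of the surface, which we prove at the primes $\ell\nmid15p$ by means of a family of bielliptic curves covering the surface 45 times.
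\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a global field $K$. Manin \cite{Man} observed that $\Br(X)$ can prevent local points, or local zero-cycles of degree 1, from coming from global ones. On K3 surfaces of degree 2 this happens in several ways. Corn and Nakahara \cite{CN} found obstructions to rational points from algebraic classes of order 2 and 3, and Hassett and V\'arilly-Alvarado \cite{HV} found obstructions on surfaces of geometric Picard rank 1.

The question behind such examples is whether there is any other obstruction. For rational points on K3 surfaces over number fields, Skorobogatov \cite{Sko} conjectured that there is none. For zero-cycles, conjectures of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predict that there is none on any variety over any global field (see \cite{CT}). In this paper we prove the prediction for zero-cycles of degree 1 on general degree 2 K3 surfaces over function fields, apart from finitely many quadratic twists of each.

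\subsection{Known cases} Over number fields, the positive results for K3 surfaces use a genus 1 fibration or a Kummer structure, together with finiteness of Tate--Shafarevich groups (e.g.\ \cite{HS}). Some have recently been made unconditional over $\Q$ \cite{CTS}, and the method has been extended conditionally to zero-cycles on quotients of products of hyperelliptic curves \cite{CTSS}.

Over function fields, the conjecture for zero-cycles follows from the integral Tate conjecture for 1-cycles on a model of $X$ over the finite field of constants \cite{Sai}, \cite{CT}. Its prime-to-$p$ part was proved in this way for conic bundles by Parimala and Suresh \cite{PS}, and for separably rationally connected varieties with a smooth model by Tian and Xu \cite{TX}, building on \cite{Tia}. Colliot-Th\'el\`ene and Swinnerton-Dyer \cite{CTSD} treated the surfaces $f+tg=0$ in $\PP^3$ over $\F(t)$, with $f,g$ constant. These include quartics, and their models are rational. For arbitrary varieties there are results of Schoen \cite{Sch} over $\Fbar_p$, and of Scavia and Suzuki \cite{SS} over finite fields. Both assume at least the Tate conjecture for divisors on all surfaces, which is open.

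\subsection{Bielliptic curves and 1-cycles} Fix a prime $p\geq7$. For a smooth ternary sextic $f$ over $K$ and $\lambda\in K^\times$, consider the K3 surface
\begin{equation}\label{k3}
X_\lambda\colon\qquad w^2=\lambda f(x,y,z)
\end{equation}
in $\PP[1,1,1,3]$. For each prime $\ell\neq p$, Lemma \ref{general} gives a dense open subset $\cU_\ell$ of the space of all ternary sextics over $\F_p$.

\begin{theorem}[Theorem \ref{hasse}]\label{A}
Let $K$ be a global field of characteristic $p\geq7$ and let $f\in\cU_2(K)$. For all $\lambda$ outside finitely many classes in $K^\times/K^{\times2}$, the following holds. If $X_\lambda$ has a family of local zero-cycles of degree 1 orthogonal to the 2-primary part of $\Br(X_\lambda)$, then it has a zero-cycle of degree 1.
\end{theorem}

No conjecture is assumed, and there is no condition on the height of $f$ or on the places of bad reduction. Surfaces of geometric Picard rank 1 are allowed. We know of no earlier unconditional result of this kind for a Zariski dense set of $K$-points of a moduli space of K3 surfaces. The theorem is deduced from a more precise one.

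\begin{theorem}[Theorem \ref{tate}]\label{B}
Let $K=\F(C)$ be a global field of characteristic $p\geq7$, let $\ell\nmid15p$ be a prime, and let $f\in\cU_\ell(K)$. For all $\lambda$ outside finitely many square classes, and every smooth projective threefold $\cX\to C$ with generic fiber $X_\lambda$, the cycle map
\[
\CH^2(\cX)\otimes\Z_\ell\to H^4(\cX,\Z_\ell(2))
\]
is surjective.
\end{theorem}

The lines meeting $f=0$ in three pairs of an involution form a curve of degree 45 in the dual plane. Their preimages in $X_\lambda$ are genus 2 curves whose Jacobians are isogenous to products of elliptic curves. Since 45 is odd, nothing is lost at the prime 2 by passing to this family. We show that a given cohomology class comes from one member of the family, defined over a finite extension of $K$, whose Jacobian has analytic rank 1. For that member the Tate conjecture is known, by the Gross--Zagier formula over function fields.

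The use of orthogonal monodromy to force the eigenvalue 1 is due to Schoen \cite{Sch}, and the search for a fiber of rank 1 is the principle of Swinnerton-Dyer's method. Schoen may enlarge the field of constants freely. We may not, so we need the integral orbits of the monodromy group. We find them by adapting the arguments of Janssen \cite{Jan} and Ebeling \cite{Ebe} on vanishing lattices to nonconstant coefficients, using perverse sheaves in the manner of Katz \cite{Kat}.

\begin{remark} We prove nothing about rational points or about number fields. We also do not treat sextics outside $\cU_\ell$, the finitely many excluded twists, or the primes $\ell=3,5,p$ in Theorem \ref{B}. These primes play no role in Theorem \ref{A}, since $X_\lambda$ always has a zero-cycle of degree 2.
\end{remark}

\section{Geometry}

Fix a prime $\ell\neq p$.

\subsection{Sextics in involution} A separable binary sextic $g$ is \emph{in involution} if $g=q_1q_2q_3$ over $\Fbar_p$, or over an algebraically closed extension, with linearly dependent quadratic forms $q_i$. The pencil they span defines a double cover $\PP^1\to\PP^1$, whose involution $\iota$ pairs off the roots of $g$.

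For each of the 15 pairings of the linear factors of $g$, the determinant of $(q_1,q_2,q_3)$ is multilinear in these factors. It is irreducible, because a dense subset of its zero locus is parametrized by $\iota$ and three roots. The product of the 15 determinants is symmetric or alternating. It does not vanish identically when two roots coincide, so it is symmetric. It is thus an irreducible invariant $R(g)$ of degree 15, the classical skew invariant (see \cite{Bol}). Let $\cS$ be the open subset of $R=0$ where $g$ is separable and exactly one determinant vanishes. It is smooth and irreducible.

For $g\in\cS$, the involution $\iota$ has two lifts to the genus 2 curve $w^2=g$. For either lift $\tilde\iota$ there are coordinates in which
\begin{equation}\label{biell}
w^2=a_0x^6+a_1x^4z^2+a_2x^2z^4+a_3z^6,\qquad \tilde\iota(x,z,w)=(-x,z,w).
\end{equation}
Let $T\simeq\Z_\ell^4$ be the Tate module of the Jacobian, let $T^\pm$ be the eigenlattices of $\tilde\iota$, and let $\Pi\subset\Sp(T)$ be the geometric monodromy group over $\cS$. It has the following properties.
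\begin{enumerate}[(i)]
\item Some element exchanges $T^+$ and $T^-$, since by \eqref{biell} the space of pairs $(g,\tilde\iota)$ is connected.
\item The stabilizer of $T^+$ acts on it through $\mathrm{SL}_2(\Z_\ell)$. This is Igusa's theorem, since the quotient of \eqref{biell} by $\tilde\iota$ is a general cubic.
\item The nodal degeneration $a_0\to0$ gives a transvection $t\mapsto t\pm\langle t,d\rangle d$, with $d$ a primitive vector of $T^+$ or $T^-$.
\end{enumerate}

Let $\psi_1=\langle\ ,\,\rangle$ be the Weil pairing. The square roots of the functions $q_i/q_j$ define a connected \'etale $(\Z/2)^2$-cover of the curve. For $\ell=2$ this gives a $\Pi$-equivariant quotient $T\to(\Z/2)^2$, and we let $\psi_2$ be the pullback of the nonzero alternating form on it. For odd $\ell$ put $\psi_2=0$.

\begin{lemma}\label{forms} The group $\Pi$ spans $\End(T\otimes\Q_\ell)$. Every $\Pi$-invariant bilinear form $T\times T\to\Q_\ell/\Z_\ell$ equals $c\psi_1$ or $c\psi_1+\psi_2$ for some $c\in\Q_\ell/\Z_\ell$.
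\end{lemma}

\begin{proof} The spaces $T^\pm\otimes\Q_\ell$ are absolutely irreducible under their stabilizer by (ii), nonisomorphic by (iii), and exchanged by (i). So $T\otimes\Q_\ell$ is absolutely irreducible, which gives the first claim.

An invariant form corresponds to an equivariant map $\phi\colon T\to T\otimes\Q_\ell/\Z_\ell$. Since $\phi$ commutes with the transvection, $\phi(d)=cd$ for some $c$. The conjugates of $d$ span $T^+\oplus T^-$, so $\phi-c$ factors through $T'=T/(T^+\oplus T^-)$. This group is zero for odd $\ell$.

For $\ell=2$, the map $1+\tilde\iota$ embeds $T'$ in $T^+/2T^+$, which is absolutely irreducible of dimension 2. If $\Hom_\Pi(T',T/2T)$ had dimension at least 2, then $T/2T\simeq T'\oplus T'$. This is impossible, since the transvection is trivial on $T'$ and not on $T/2T$. So there is at most one nonzero invariant form modulo multiples of $\psi_1$. The nonzero degenerate form $\psi_2$ is one.
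\end{proof}

\begin{lemma}\label{quat} Let $k$ be an infinite field, let $g\in\cS(k)$, and let $Z$ be the curve $w^2=g$. The $(\Z/2)^2$-cover above descends to a torsor $\delta$ on $Z$ under a $k$-group $N$. There is a central extension
\[
1\to\mu_2\to\tilde N\to N\to1,
\]
with $\tilde N$ a form of the quaternion group, such that the obstruction in $H^2(Z,\mu_2)$ to lifting $\delta$ to $\tilde N$ maps to zero in $\Br(Z)$.
\end{lemma}

\begin{proof} The roots of $g$ give three geometric points of $\PP^1/\iota\simeq\PP^1_k$. There is a unique geometric $(\Z/2)^2$-cover branched at these points, and it has genus 0. Marking a point over an unramified $k$-point makes it rigid, so it descends to a copy of $\PP^1_k$. Let $N\subset\mathrm{PGL}_2$ be its group of deck transformations, and let $\tilde N$ be the preimage in $\mathrm{SL}_2$. The normalized pullback of the cover to $Z$ is $\delta$. The Brauer class in question is the class of the twist of $\PP^1$ by $\delta$. This twist has a section, because $\delta$ maps equivariantly to $\PP^1$.
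\end{proof}

\subsection{A curve of degree 45} The invariant $R$ has weight $15\cdot6/2=45$. So for a ternary sextic $f$, the expression $R(f|_{\mathfrak l})$ is a form of degree 45 in the coordinates of the line $\mathfrak l$. Let $B$ be its zero scheme in the dual plane.

\begin{lemma}\label{general} There is a dense open set $\cU_\ell$ of smooth sextics, defined over $\F_p$ and stable under scaling, such that for $f\in\cU_\ell$:
\begin{enumerate}[(i)]
\item $B$ is a geometrically integral curve, and $f|_{\mathfrak l}\in\cS$ for general $\mathfrak l\in B$;
\item the curves $w^2=f|_{\mathfrak l}$, for $\mathfrak l\in B$, have geometric monodromy group $\Pi$;
\item for some geometric point $\mathfrak l$ of $B$, the form $f|_{\mathfrak l}$ has one double root and four simple roots.
\end{enumerate}
\end{lemma}

\begin{proof} The Frattini subgroup of the compact $\ell$-adic Lie group $\Pi$ is open. Let $\tilde\cS\to\cS$ be the corresponding connected finite \'etale cover. Condition (ii) says that the induced cover $\tilde B$ of an open subset of $B$ is geometrically irreducible. All three conditions are therefore constructible, and we may assume that $f$ is generic.

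For $P\in\PP^1$, consider the function $g\mapsto g(P)$ on $\tilde\cS$. The action $g\mapsto t^2g$ of $\G_m$ lifts to $\tilde\cS$. So the algebraic closure of $\Fbar_p(g(P))$ in the function field of $\tilde\cS$ is generated by a root of $g(P)$. But $g(P)$ vanishes simply along the divisor where a root of $g$ passes through $P$. Hence the general fiber of this function is irreducible, and by homogeneity so are all nonzero fibers.

Now consider triples consisting of a sextic $f$ and two points of $\tilde B$ over distinct lines, which meet at $P$. They form an affine bundle over the space of pairs of lines with points $g,g'$ of $\tilde\cS$ on them satisfying $g(P)=g'(P)$. The part with $g(P)\neq0$ is irreducible by the previous paragraph, and the rest has smaller dimension. Thus $\tilde B\times\tilde B$ is irreducible for generic $f$, so $\tilde B$ is geometrically irreducible.

The hypersurface of pairs $(f,\mathfrak l)$ with $R(f|_{\mathfrak l})=0$ is integral, so $B$ is integral for generic $f$. Its geometric multiplicity is a power of $p$ dividing 45, hence is 1. This proves (i) and (ii).

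The sextics equivalent to \eqref{biell} with $a_0=0$ form a locus of codimension 2. At a general such $g$, its tangent space is a hyperplane in the space of multiples of $z$. Choose a quintic $h$ such that $z\nmid h$ and $zh$ is outside this hyperplane, and put $f=g+yh$. Moving the line $y=0$ moves $f|_{\mathfrak l}$ in the directions $xh$ and $zh$, which are transversal to the locus. This intersection persists for generic $f$, which proves (iii).
\end{proof}

\subsection{Twists} Let $K=\F(C)$, with $C$ a smooth projective geometrically connected curve over the finite field $\F$. Fix $f\in\cU_\ell(K)$ and put $X=X_\lambda$. Let $\pi\colon Y\to B$ be the family of curves $w^2=\lambda f|_{\mathfrak l}$. Counted with multiplicity, 45 lines of $B$ pass through a general point of $\PP^2$. So the map $Y\to X$ has degree 45.

Choose a smooth affine dense open $B^\circ\subset B$ over which $f|_{\mathfrak l}\in\cS$ and the construction of Lemma \ref{quat} spreads out. It can be chosen independently of $\lambda$. Put $\V=R^1\pi_*\Z_\ell(1)$ on $B^\circ$, and write a subscript $\Q$ for $\otimes\,\Q_\ell$. We will assume that
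\begin{equation}\label{T}
H^1(B^\circ_{K^s},\V_\Q)^{\Gal(K^s/K)}=0.
\end{equation}

\begin{lemma}\label{twists} Condition \eqref{T} holds for all but finitely many square classes $\lambda$.
\end{lemma}

\begin{proof} The representation for $\lambda$ is the twist of the representation for $\lambda=1$ by the character of $K(\sqrt\lambda)/K$. A finite-dimensional representation contains only finitely many characters.
\end{proof}

\section{Arithmetic}

\subsection{Models} Cohomology of a variety over $\F$ is taken over $\F$ unless a geometric base is indicated. A class is \emph{algebraic} if it is a $\Z_\ell$-linear combination of cycle classes.

Extend the data over $B^\circ$ to a smooth proper family $\cY^\circ\to\cB^\circ$, where $\cB^\circ$ is an affine surface smooth over $C$. By resolution of threefolds \cite{CP}, it extends to a morphism $\pi\colon\cY\to\cB$ of smooth projective $\F$-varieties over $C$. The sheaf $\V$ is pure of weight $-1$. It is tamely ramified along every divisor, because the Jacobian becomes semistable over its 3-torsion field and $p\nmid|\mathrm{GSp}_4(\F_3)|=2^8\cdot3^4\cdot5$.

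Most of the paper is devoted to the following statement.

\begin{theorem}\label{rel} Assume \eqref{T}. If $\xi\in H^4(\cY,\Z_\ell(2))$ and $\pi_*\xi\in H^2(\cB,\Z_\ell(1))$ is algebraic, then $\xi$ is algebraic.
\end{theorem}

We use \eqref{T} in the following form:
\begin{equation}\label{T2}
\text{Frobenius does not have the eigenvalue 1 on }H^3_c(\cB^\circ_\Fbar,\V_\Q(1)).
\end{equation}
Indeed, the dual of this space is $H^1(\cB^\circ_\Fbar,\V_\Q)$. It injects into $H^1(B^\circ_{K^s},\V_\Q)$, because $T^\Pi=0$.

\subsection{Discs} The degenerate fibers of $\pi$ can be complicated. We replace them by affine lines, without losing any cohomology class.

\begin{lemma}\label{discs} The family $\cY^\circ\to\cB^\circ$ extends to a smooth morphism $\pi^+\colon\cY^+\to\cB^+$ of smooth varieties, mapping to $\cY\to\cB$, with the following properties.
\begin{enumerate}[(i)]
\item $\cB^+\setminus\cB^\circ$ is a disjoint union of affine lines over finite extensions of $\F$, called \emph{discs}. Each arises from a blowup of $\cB$ by blowing up a smooth closed point of the boundary and deleting the strict transform of the boundary. Over each disc, $\pi^+$ is a projection $\A^2\to\A^1$.
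\item The pushforward $H^4_c(\cY^+,\Z_\ell(2))\to H^4(\cY,\Z_\ell(2))$ is surjective.
\item $\cB^+=\cB^*\setminus\{o\}$, where $\cB^*$ is a normal projective surface and $o\in\cB^*(\F)$.
\item Along some disc, the inertia invariants of $\V$ have rank 3.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\Delta$ be the reduced divisor $\cY\setminus\cY^\circ$, and let $y$ be a smooth closed point of $\Delta$. We first construct one disc whose plane $\A^2_{\F(y)}$ is contracted to $y$ and has multiplicity 1 in the pullback of $\Delta$.

Put $k=\F(y)((s))$, and let $\gamma\in\cY^\circ(k)$ be an arc through $y$ transversal to $\Delta$. The map $\pi$ is open on $k$-points, so we can perturb the two local coordinates $\beta_1,\beta_2$ of $\beta=\pi(\gamma)$ freely. Arrange that $d\beta_1\neq0$ and that $\beta_2$ generates $k$ over $\F(\pi(y))((\beta_1))$. Then $\beta$ is the normalization of a formal branch.

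After finitely many blowups, this branch is smooth and transversal to the boundary at a smooth point with residue field $\F(y)$. There we have formal coordinates $s,u$ in which the boundary is $s=0$ and the branch is $u=0$; we take $s$ algebraic. Another $m$ blowups along the branch give a disc, whose formal neighborhood is $|u|\leq|s|^m$.

Choose a rational function $z$ such that $(\pi,z)$ is \'etale at the $k$-point $\gamma$. Put $z'=(z-z_0)/s^{m'}$, where $z_0\in\F(\cB)$ and $z_0(\beta)$ is very close to $z(\gamma)$. For $m\gg m'\gg0$, the inverse function theorem gives a section of $(\pi,z')$ over the polydisc $|u|\leq|s|^m$, $|z'|\leq1$, with values congruent to $\gamma$ modulo $s^2$. So the normalization in $\F(\cY)$ of the product of our surface with the $z'$-line is \'etale over that product along a copy of $\A^2_{\F(y)}$. Gluing a small neighborhood of this copy to $\cY^\circ$ gives what we want. Finitely many points $y$ can be treated at once by choosing distinct branches.

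By Chebotarev's theorem, we can choose the points $y$ so that every nonzero element of the finite group $H^1(\Delta_{\rm sm},\Z/\ell)$ is nonzero at one of them. The same then holds for $H^1(\Delta_{\rm sm},\Q_\ell/\Z_\ell)$.

By duality, (ii) says that pullback is injective on $H^3(\cY,\Q_\ell/\Z_\ell(1))$. A class in the kernel comes from some $\chi\in H^3_\Delta(\cY,\Q_\ell/\Z_\ell(1))$. After subtracting the boundary of a class on $\cY^\circ$, we may assume that $\chi$ pulls back to zero in cohomology with supports on $\cY^+$. By purity, $\chi$ is determined by its image in $H^1(\Delta_{\rm sm},\Q_\ell/\Z_\ell)$, and its pullback to $\A^2_{\F(y)}$ is its value at $y$. So $\chi=0$. This proves (ii), which remains true if more discs are added.

The fibers of $Y\to B$ are geometrically reduced. So each component of $\cB\setminus\cB^\circ$ dominating $C$ has infinitely many closed points that lift, with the same residue field, to points where $\pi$ is smooth. Blowing up such a point and its lift once gives a disc. We add many discs of this kind on each such component. By Lemma \ref{general}(iii), this gives (iv).

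Let $\tilde\cB$ be the resulting blowup of $\cB$. The curve $\tilde\cB\setminus\cB^+$ is geometrically connected, because $\cB^\circ$ is affine and the closure of each geometric disc meets this curve just once. It contains no whole fiber over $C$, because every component of $\Delta$ contains one of the points $y$. So its vertical part is negative definite. The last blowups make the self-intersections of its horizontal components as negative as we like, without changing the other intersection numbers. So we may assume that the whole curve is negative definite. Over a finite field it then contracts to a point of a normal projective surface \cite[Theorem 2.9]{Art}.
\end{proof}

\subsection{Reduction to ample classes} Write $j$ for the inclusion of $\cB^\circ$. Put
\[
\cK=\tau_{\geq-1}\bigl(R\pi^+_!\Z_\ell(1)[2]\bigr),
\]
extended by zero at $o$. The fibers over the discs are affine lines, so on $\cB^+$ we have triangles
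\begin{equation}\label{tri}
j_!\Z_\ell(1)[2]\to R\pi^+_!\Z_\ell(1)[2]\to\cK,\qquad j_!\V[1]\to\cK\xrightarrow{\deg}\Z_\ell.
\end{equation}
Let $\epsilon\in H^2(\cB^+,j_!\V)$ be the class of the second triangle. We claim that $\epsilon$ is torsion. On $\cB^\circ$ it is killed by 2, the degree of the canonical class of a fiber. By tameness, the sheaves $R^ij_*\V$ on a disc are pulled back from the closed point that was blown up. They have weights $<0$ for $i=0$ and $>0$ for $i=1$. So the cohomology of $Rj_*\V$ on a disc is finite, and the claim follows. We fix a splitting of the second triangle over $\Q_\ell$.

Put $\Sigma=H^2(\cB^*,\cK(1))$. The degree map sends $\Sigma$ to $H^2_c(\cB^+,\Z_\ell(1))=H^2(\cB^*,\Z_\ell(1))$, with finite cokernel. Let $\Sigma'\subset\Sigma$ be the preimage of $\Pic(\cB^*)\otimes\Z_\ell$. Consider the classes in $H^4_c(\cY^+,\Z_\ell(2))$ whose pushforward to $\cY$ is algebraic, and let $\Sigma^\alg$ be their image in $\Sigma$.

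\begin{lemma}\label{reduce} Suppose that every $\eta\in\Sigma$ whose degree is the class of an ample line bundle has a prime-to-$\ell$ multiple in $\Sigma^\alg$. Then Theorem \ref{rel} holds.
\end{lemma}

\begin{proof} Ample classes are dense in $\Pic(\cB^*)\otimes\Z_\ell$, and the image of $\ell\Sigma'$ is open. So every coset of $\ell\Sigma'$ in $\Sigma'$ contains such an $\eta$. By Nakayama's lemma, $\Sigma'\subset\Sigma^\alg$.

Lift $\xi$ to $\xi^+\in H^4_c(\cY^+,\Z_\ell(2))$. The degree of $\xi^+$ becomes algebraic on $\tilde\cB$, where it is orthogonal to the contracted curves. A line bundle orthogonal to these curves is a difference of two nef and big bundles orthogonal to them. These are semiample \cite[Corollary 0.3]{Kee}, so a multiple of the bundle descends to $\cB^*$. Also, the kernel of pullback from $\cB^*$ to $\tilde\cB$ is a quotient of the finite group $H^1(\tilde\cB\setminus\cB^+,\Z_\ell(1))$. So a multiple of $\deg\xi^+$ lies in $\Pic(\cB^*)\otimes\Z_\ell$. This subgroup is saturated by the Kummer sequence. Hence $\xi^+$ maps to $\Sigma'\subset\Sigma^\alg$.

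By \eqref{tri}, $\xi$ is then algebraic modulo the image of $H^4_c(\cB^\circ,\Z_\ell(2))$. By duality and Chebotarev's theorem, this group is generated by closed points. Their images are classes of fibers of $\pi$.
\end{proof}

\subsection{The torsor of lifts} Fix $\eta$ with ample degree $L$. We may assume that $L$ is very ample. Let $r$ be large and prime to $\ell$, and replace $\eta$ by $r\eta$. Implied constants below do not depend on $r$.

Let $P=|L^r|$, let $\cD\subset\cB^*\times P$ be the universal curve, and let $\cZ$ be its complement. Let $P_0\subset P$ be the affine space of curves avoiding $o$. Let $U\subset P_0$ be the open set of smooth curves transversal to the discs. For a geometric point $D$ of $U$, put $D^\circ=D\cap\cB^\circ$ and
\[
\Lambda=H^2(\cB^*\setminus D,j_!\V(1)),\qquad V=H^1_c(D^\circ,\V),\qquad W=H^1(D,j_*\V_\Q),
\]
all taken geometrically. By tameness these form lisse sheaves on $U$, compatibly with base change. So they are modules under $G=\pi_1(U)$ and $\Gamma=\pi_1(U_\Fbar)$. The module $V$ is torsion-free, and there is an exact sequence
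\begin{equation}\label{gysin}
H^2_c(\cB^\circ_\Fbar,\V(1))\to\Lambda\to V\to H^3_c(\cB^\circ_\Fbar,\V(1)).
\end{equation}
The space $W$ carries a nondegenerate $G$-invariant quadratic form. It is pure of weight 0, hence semisimple under $\Gamma$ \cite[3.2.3, 3.4.1]{Del}. Let $W_0\subset W$ be the image of $\Lambda_\Q$.

On $\cB^*\times P_0$, the degree of $\eta$ is the class of $\cD$. Combining \eqref{tri} with the localization sequence, we find that $\eta$ lifts on $\cZ_{P_0}$ to a class
\[
\tilde\eta\in H^3(\cZ_{P_0},j_!\V(1))
\]
whose residue along $\cD_U$ is $\pm\epsilon$. The fibers of $\cZ\to P$ are affine surfaces, so they have no geometric $H^3$. Hence $\tilde\eta$ gives a class in $H^1(U,\Lambda)$, that is, a $\Lambda$-torsor $A$ with an action of $G$. Likewise $\epsilon$ gives the $V$-torsor $A_0$ of elements of degree 1 in $H^0(D,\cK)$. After changing the sign of $A$ if necessary, we get an equivariant map $A\to A_0$ over $\Lambda\to V$.

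\begin{lemma}\label{bsd} Let $b\in U$ be a closed point. Suppose that its Frobenius fixes a point of $A$ and has 1 as a simple eigenvalue on $W$. Then $[\F(b):\F]\,\eta\in\Sigma^\alg$.
\end{lemma}

\begin{proof} We work over $\F(b)$ and take the corestriction at the end. The first hypothesis says that $\tilde\eta$ vanishes in $H^3(\cZ_b,j_!\V(1))=H^1(\F(b),\Lambda)$. So $\eta$ is the Gysin image of a class $v\in H^0(D_b,\cK)$.

Let $S^+\subset\cY^+$ be the preimage of $D_b$, and let $S$ be a smooth compactification mapping to $\cY$ and to $D_b$. The obstruction to lifting $v$ to $H^2_c(S^+,\Z_\ell(1))$ lies in $H^3_c(D_b^\circ,\Z_\ell(1))=H^3(D_b,\Z_\ell(1))=\Z_\ell$, and it vanishes on $S$. Since $S\to D_b$ has a multisection, the obstruction is zero. It remains to show that $H^2(S,\Z_\ell(1))$ is algebraic.

Let $J$ be the Jacobian of the generic fiber of $S\to D_b$, over the function field $k$ of $D_b$. By the second hypothesis, $J$ has analytic rank 1. The two lifts of $\iota$ are defined over a quadratic \'etale $k$-algebra $k'$, and $J$ is isogenous to the Weil restriction of an elliptic curve over $k'$. So we have either one elliptic curve of analytic rank 1, or two of analytic ranks 1 and 0.

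An elliptic curve of analytic rank at most 1 over a global function field has rank equal to its analytic rank. This is due to Tate \cite{Tat} in rank 0 and to Qiu \cite{Qiu} in rank 1 (see also Ulmer \cite{Ulm}). So $J(k)$ has rank 1. Hence $S$ satisfies the Tate conjecture and the $\ell$-primary part of $\Br(S)$ is finite \cite{Tat}. The Kummer sequence gives $H^2(S,\Z_\ell(1))=\Pic(S)\otimes\Z_\ell$.
\end{proof}

\subsection{Two invariants} The rational splitting of $\cK$ gives an equivariant affine map $A\to W$, written $v\mapsto\bar v$. The class of $\bar v$ in $W/W_0$ does not depend on $v$, so it is $G$-invariant. By \eqref{T2} and \eqref{gysin} it is zero. Thus $\bar v\in W_0$, and
\[
\nu_1(v)=\bar v\cup\bar v\in\Q_\ell
\]
is a $G$-invariant function on $A$.

For $\ell=2$ we need a second function, modeled on the lifting invariant of Fried and Serre \cite{Ser}. The degree 1 sections of the two-term complex $\cK/2$ form a gerbe banded by $j_!\V/2$. By duality, the torsor $\delta$ of Lemma \ref{quat} gives a morphism $\cK/2\to N[1]$ on $\cB^\circ$. So an object $v$ of this gerbe gives an $N$-torsor $\delta(v)$. A local section $\sigma$ of $\pi^+$ gives an object, with $\delta(\sigma)=\sigma^*\delta$.

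Let $\Theta$ be the henselization of $\cB^+$ along the discs, and let $\Theta^\circ$ be the complement of the discs in $\Theta$. Since $\pi^+$ is smooth and has a section over the discs, it has a section $\sigma$ over $\Theta$. We have $\Pic(\Theta^\circ)=0$. By Lemma \ref{quat}, the torsor $\sigma^*\delta$ therefore lifts to an $\tilde N$-torsor on $\Theta^\circ$. Fix such a lift.

The band $j_!\V/2$ vanishes on the discs. So an object over $D$ is uniquely isomorphic to $\sigma$ near each point of $D\setminus D^\circ$. For $v\in A$, let
\[
\nu_2(v)\in H^2_c(D^\circ,\mu_2)=\Z/2
\]
be the obstruction to lifting $\delta(v)$ to $\tilde N$ compatibly with the fixed lift near these points. All choices were made over $\F$, so $\nu_2$ is $G$-invariant. The connecting map of a central extension is quadratic, and its second difference is the cup product for the commutator pairing (see \cite[\S2]{PR}). So the second difference of $\nu_2$ is the cup product on $V$ defined by $\psi_2$. For odd $\ell$ put $\nu_2=0$.

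\section{Orbits of the monodromy group}

We show that $\nu_1$ and $\nu_2$ separate the general orbits of $\Gamma$ on $A$.

\subsection{A large singularity} Choose coprime integers $m_1<m_2$ in $[r/10,r/5]$, both prime to $p$. Choose monic $\varphi_1,\varphi_2\in\Fbar[x]$ of these degrees such that $\varphi_1(x)+\varphi_2(y)$ is a Morse function with distinct critical values. Let $E$ be the smooth projective curve
\[
\varphi_1(x)+\varphi_2(y)=\tau
\]
over $\Fbar(\tau)$. Its geometric first cohomology $H$ is a unimodular symplectic $\Z_\ell$-lattice of rank $(m_1-1)(m_2-1)\gg r^2$.

The pencil lifts to characteristic 0 with its critical values remaining distinct. By specialization of tame fundamental groups, its monodromy group $\Gamma_H$ is the $\ell$-adic closure of that of the complex singularity $x^{m_1}+y^{m_2}$. This singularity deforms to $E_6$, so the group is known by work of Wajnryb, Chmutov and Janssen \cite{Jan}. For odd $\ell$ it is $\Sp(H)$. For $\ell=2$ it is the stabilizer in $\Sp(H)$ of a quadratic form $q\colon H/2H\to\Z/2$ refining the pairing.

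Put $q=0$ for odd $\ell$. Call $h\in H$ \emph{singular} if it is primitive and $q(h)=0$. By Witt's theorem and Hensel's lemma, $\Gamma_H$ is transitive on tuples of vectors that are independent modulo $\ell$ and have given pairings and given values of $q$. In particular it is transitive on singular vectors.

\begin{lemma}\label{local} There are compatible decompositions $\Lambda=\Lambda'\oplus(H\otimes T)$ and $A=A'\times(H\otimes T)$ with the following properties. On $H\otimes T$, cup products are given up to sign by the pairing on $H$. The group $\Gamma$ contains elements preserving the decompositions and acting on $H\otimes T$ as any given element of $\Gamma_H\times\Pi$. Those for $\Gamma_H\times1$ can be chosen to act trivially on $A'$.
\end{lemma}

\begin{proof} Let $k=\Fbar(\cB)$, and let $x,y$ be local coordinates at the tautological point $x_0\in\cB^\circ(k)$. The bundle $L^r$ separates $m_2$-jets at $x_0$, and the sections with zero jet still embed $\cB^*\setminus\{x_0\}$. So there is a section over $k(\tau)[[t]]$ with jet
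\[
t^{m_1m_2}\bigl(\varphi_1(x/t^{m_2})+\varphi_2(y/t^{m_1})-\tau\bigr)
\]
whose special fiber $D_0$ is defined over $k$, avoids $o$, and is smooth and transversal to the discs away from $x_0$.

Blow up $(x,y,t)$ with weights $(m_2,m_1,1)$. The special fiber becomes the union of $E$ and the normalization of $D_0$, meeting transversally at one point. Hence the generic fiber $D$ lies in $U$, the Milnor fiber at $x_0$ has first cohomology $H$, and
\[
V=H^1_c(D_0^\circ,\V)\oplus(H\otimes T).
\]
The Galois group of $k(\tau)((t))$ maps to $\Gamma$. Its action on $H$ and $T$ contains $\Gamma_H\times\Pi$, by Lemma \ref{general}(ii).

The complex $\cK$ is constant on the Milnor fiber, so restriction gives an equivariant map $A\to A_0\to H\otimes T$. Up to twist, the dual of $\Lambda/\ell^n$ is the relative group $H^2(\cB^*,D;Rj_*(\V/\ell^n))$. The vanishing cycles of this pair are concentrated at $x_0$ in degree 2, where they equal $H\otimes T/\ell^n$. Dualizing gives an equivariant map $H\otimes T\to\Lambda$ that lifts the inclusion into $V$. These two maps give the decompositions, with $A'\simeq A/(H\otimes T)$.

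A character $\Lambda\to\Z/\ell^n$ that kills $H\otimes T$ has zero vanishing part, so it comes from the pair $(\cB^*,D_0)$. By proper base change it extends over the strict henselization of $P_{\bar k}$ at $D_0$. Its pairing with $\tilde\eta$ lies in the first cohomology of that strictly local scheme, and so vanishes. Hence the Galois group of $\bar k(\tau)((t))$ acts trivially on $A'$.
\end{proof}

We regard $\Gamma_H$ as acting on $A$ in this way. Write $v=(v',u)\in A$ with $u=\sum_{i=1}^4u_i\otimes t_i$, where $t_i$ is a basis of $T$. Call $v$ \emph{full} if the $u_i$ are independent modulo $\ell$. Let $\Gamma^+\subset\Gamma$ be the kernel of the determinant on $W_0$.

\begin{theorem}\label{orbits} For large $r$:
\begin{enumerate}[(a)]
\item the $\Gamma$-translates of $H\otimes T$ span $\Lambda$;
\item two full points of $A$ with the same $\nu_1$ and the same $\nu_2$ are conjugate under $\Gamma^+$;
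\item $W_0$ is nondegenerate, and the image of $\Gamma$ in $\mathrm O(W_0)$ is open and contains an element of determinant $-1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of (a)} We work over $\Fbar$. By Nakayama's lemma, it suffices to show that $\Gamma_H$ acts nontrivially on every nonzero $\Gamma$-quotient of $\Lambda/\ell\Lambda$.

Let $n=\dim P$. Since $\cB^\circ$ is affine, $\cP=j_!(\V/\ell)[2]$ is a perverse sheaf on $\cB^*\subset P^\vee$. Pull it back to $\cZ$, take the direct image on $P$, and shift by $n$. Call the result $\cR$. Since $\cZ\to P$ is affine, $\cR$ lies in perverse degrees $\leq0$. On $U$, the sheaf ${}^pH^0\cR$ is $(\Lambda/\ell\Lambda)[n]$.

Up to constant complexes, $\cR$ is the Radon transform of $\cP$. Recall that the Radon transform induces an exact equivalence between perverse sheaves on $P^\vee$ and on $P$, both taken modulo constant sheaves \cite{Bry}. The proof uses only Artin vanishing and the inversion formula, so it applies with coefficients in $\F_\ell$ (see \cite[\S1.6]{Bei}).

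The space $\Hom(\cR,\F_\ell[n])$ is dual to $H^{2n}(\cZ,\cP)$. Since $\cZ$ is an affine bundle over $\cB^*$, this equals $H^{2n}(\cB^*,\cP)=0$. So a simple quotient $\cQ$ of ${}^pH^0\cR$ is not constant. As $\cP$ has no constant subquotient on $P^\vee$, the sheaf $\cQ$ corresponds to a simple quotient of $\cP$. Such a quotient is $j_{!*}M[2]$ for a nonzero lisse quotient $M$ of $\V/\ell$.

It follows that the only nontrivial $\Gamma$-constituent of $H^1(D,j_*M)$, if any, is the generic stalk of $\cQ$. The degeneration in Lemma \ref{local} exhibits $H\otimes M_{x_0}$ as a $\Gamma_H$-summand of $H^1(D,j_*M)$. Since $H/\ell H$ is irreducible and nontrivial, $\Gamma_H$ acts nontrivially on the generic stalk of $\cQ$.

Finally, a nonzero $\Gamma$-quotient of $\Lambda/\ell\Lambda$ extends to a perverse quotient of ${}^pH^0\cR$. That quotient has a simple quotient $\cQ$, and (a) follows.

\subsection{Eichler transformations} We first find generators of $\Gamma$ that move very little of $H$.

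\begin{lemma}\label{small} The group $\Gamma$ is topologically generated by elements $\gamma$ such that the span of $\{\gamma v-v:v\in A\}$ has $O(r)$ generators over $\Z_\ell$.
\end{lemma}

\begin{proof} Since $P$ is simply connected, $\Gamma$ is generated by the inertia groups $I$ of the divisors in $P\setminus U$. The kernel of $\Lambda\to V$ has $O(1)$ generators by \eqref{gysin}, and $V$ is torsion-free. So it suffices to show that $V_\Q^I$ has codimension $O(r)$.

The total space of the curves $D^\circ$ is smooth and is affine over $P$. By Artin vanishing, the sheaf on $P$ with stalks $H^1_c(D^\circ,\V_\Q)$ has no local section supported on a proper closed subset. So its stalk at any point of a divisor injects into the corresponding $V_\Q^I$.

Fix a general $D'\in|L^{r-1}|$. Every divisor in $P$ meets the linear space $D'+|L|$. At a point $D'+D''$, the stalk maps to $H^1_c(D'^\circ,\V_\Q)$ with cokernel of dimension at most $4L^2$, since $D''$ has at most $L^2$ components. By adjunction and tameness, both $V_\Q$ and $H^1_c(D'^\circ,\V_\Q)$ have dimension $4r^2L^2+O(r)$.
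\end{proof}

Let $\sM$ be the $\Z_\ell$-module of pairs $x=(i_x,p_x)$, where $i_x\colon T\to\Lambda$ is linear and $p_x\colon A\to T$ is affine. We also write $p_x$ for its linear part. The group $\Gamma$ acts by $\gamma x=(\gamma i_x,p_x\gamma^{-1})$. Embed $H$ in $\sM$ by
\[
i_h(t)=h\otimes t,\qquad p_h(v',u)=\sum_i\langle h,u_i\rangle t_i.
\]
For $\rho=(\rho_1,\rho_2)\in\End(T)^2$, put $h[\rho]=(i_h\rho_1,\rho_2p_h)$. Then
\[
\sM=\bigl(H\otimes\End(T)^2\bigr)\oplus\sM',
\]
where $\sM'$ consists of the pairs involving only $\Lambda'$ and $A'$. The group $\Gamma_H$ acts trivially on $\sM'$. By Lemma \ref{local}, $h[\rho,\rho^{-1}]$ is a $\Gamma$-translate of $h$ for every $\rho\in\Pi$.

Let $h$ be singular, let $x\in\sM$ satisfy $p_hi_x=p_xi_h=0$, and let $c\in\End(T)$. Define a unipotent automorphism of $A$ by
\[
E(h,x,c)(v)=v+i_x\,p_h(v)+i_h\bigl(p_x(v)+c\,p_h(v)\bigr).
\]
Direct computation gives $E(h,y,d)E(h,x,c)=E(h,x+y,c+d+p_yi_x)$. Let $\sX_h$ be the set of $x$ such that $E(h,x,c)$ is induced by an element of $\Gamma$ for some $c$. It is a closed subgroup, hence a submodule, and it is stable under the stabilizer of $h$. It contains every $e\in h^\perp\subset H$, because $E(h,e,c)\in\Gamma_H$ for an integer $c\equiv q(e)\pmod2$.

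Let $\sR$ be the module of $\rho\in\End(T)^2$ such that $e[\rho]\in\sX_h$ for all singular $h$ and all $e\in h^\perp$. Let $\sX$ be the module of $x\in\sM'$ that lie in every $\sX_h$. By transitivity of $\Gamma_H$, both conditions need only be checked for one $h$.

\begin{lemma}\label{eichler} The module $\sM_0=(H\otimes\sR)\oplus\sX$ contains every $\Gamma$-translate of $H$.
\end{lemma}

\begin{proof} It contains $H$. So it suffices to show that $\gamma y\in\sM_0$ for $y\in\sM_0$ and $\gamma$ as in Lemma \ref{small}.

The image of the map $h\mapsto\gamma h-h$ on $H$ has $O(r)$ generators. So $\gamma$ fixes a direct summand of $H$ of corank $O(r)$. The components of $y$ in $H\otimes\sR$ and of $\gamma y$ in $H\otimes\End(T)^2$ can each be written using at most 32 vectors of $H$. Since $H$ has rank $\gg r^2$, we can find $h,h'$ orthogonal to all these vectors, with $\langle h,h'\rangle=1$ and with $h$ singular and fixed by $\gamma$. Then $y\in\sX_h$, so $\gamma y\in\sX_h$.

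Put $H_1=\{h,h'\}^\perp$, and write $\gamma y=\sum e_k[\rho_k]+x$, where $e_k$ is a basis of $H_1$ and $x\in\sM'$. The stabilizer of $h$ and $h'$ in $\Gamma_H$ preserves $\sX_h$. It acts absolutely irreducibly and nontrivially on $H_1/\ell H_1$, so its $\Z_\ell$-span in $\End(H_1)\times\Z_\ell$ is everything. Hence $x\in\sX_h$, and $e[\rho_k]\in\sX_h$ for all $e\in H_1$. Applying $E(h,e',c)\in\Gamma_H$, with $e'\in H_1$ and $\langle e',e\rangle=1$, shows that $h[\rho_k]\in\sX_h$ too. Thus $\rho_k\in\sR$ and $x\in\sX$.
\end{proof}

\subsection{Proof of (b)} We use only $\Gamma_H$ and the maps $E(h,x,c)$, which have determinant 1 on $W_0$.

Let $v=(v',u)$ be full, and let $x\in\sX$ and $a\in T$. Choose a singular $h$, independent of the $u_i$ modulo $\ell$, with $p_h(v)=a$. Then
\[
E(h,x,c)(v)=(v'+i_x(a),\ u+h\otimes t)
\]
for some $t\in T$, and this point is again full. By (a) and Lemma \ref{eichler}, the elements $i_x(a)$ generate $\Lambda'$. So we may assume that our two points have the same component $v'$.

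Let $\sQ$ be the quotient of $T\otimes T$ by the elements $a\otimes b+b\otimes a$, and put
\[
Q(u)=\sum_{i<k}\langle u_i,u_k\rangle\,t_i\otimes t_k+\sum_iq(u_i)\,t_i\otimes t_i\in\sQ.
\]
This is a quadratic map. We have $Q(e\otimes a)=q(e)\,a\otimes a$, and the polarization of $Q$ sends $(e\otimes a,e'\otimes b)$ to $\langle e,e'\rangle\,a\otimes b$. Full points with the same $v'$ and the same $Q(u)$ are conjugate under $\Gamma_H$, and every value of $Q$ occurs. Let $\sQ_0\subset\sQ$ be the group of those $z$ such that adding $z$ to $Q(u)$ never changes the $\Gamma^+$-orbit.

Fix $\rho\in\Pi$, a singular $h$, and $e\in h^\perp$ independent of $h$ modulo $\ell$. By Lemma \ref{eichler}, some $E(h,e[\rho,\rho^{-1}],c)$ comes from $\Gamma$. Given $a,b\in T$, every value of $Q$ is attained at a point $v=(v',u)$ with $p_h(v)=a$, $p_e(v)=b$, and $h,e,u_1,\dots,u_4$ independent modulo $\ell$. Our transformation fixes $v'$ and adds $e\otimes\rho a+h\otimes(\rho^{-1}b+ca)$ to $u$. So it changes $Q(u)$ by
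\[
\rho a\otimes b+(\rho^{-1}b+ca)\otimes a+q(e)\,\rho a\otimes\rho a.
\]
This element therefore lies in $\sQ_0$. Subtracting its value for $b=0$ gives
\[
\rho a\otimes b-a\otimes\rho^{-1}b\in\sQ_0.
\]
Hence the orbit of a full point $(v',u)$ depends only on $v'$ and on the image of $Q(u)$ in the coinvariants $\sQ_\Pi$.

A character of $\sQ_\Pi$ is a $\Pi$-invariant bilinear form on $T$. By Lemma \ref{forms}, this image is determined by $\psi_1(Q(u))$ and $\psi_2(Q(u))$. Finally,
\[
\nu_1(v',u)-\nu_1(v',0)=\pm2\psi_1(Q(u)),\qquad\nu_2(v',u)-\nu_2(v',0)=\psi_2(Q(u)).
\]
Indeed, in each equation both sides are $\Gamma_H$-invariant and have the same polarization, and $H\otimes T$ has no nonzero $\Gamma_H$-invariant additive function. This proves (b).

\subsection{Proof of (c)} By \eqref{gysin}, $\Gamma$ acts trivially on $W/W_0$. By (a), $W_0$ has no nonzero trivial quotient. Since $W$ is semisimple, $W_0$ is the orthogonal complement of $W^\Gamma$ and is nondegenerate. It is the orthogonal sum of $H\otimes T_\Q$ and the image of $\Lambda'_\Q$.

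For singular $h$, put $F_h=h\otimes T_\Q$. This is an isotropic subspace of $W_0$. The map $E(h,x,c)$ lies in the unipotent radical of its stabilizer. The abelianization of that radical is $\Hom(T_\Q,F_h^\perp/F_h)$, and there $E(h,x,c)$ maps to $i_x$. By Lemma \ref{eichler}, we can take for $x$ any $e[\rho,\rho^{-1}]$ with $e\in h^\perp$ and $\rho\in\Pi$, or the $\sM'$-component of any $\Gamma$-translate of an element of $H$. By (a), the images of these $i_x$ span $F_h^\perp/F_h$. Their span is stable under right multiplication by $\Pi$, so by Lemma \ref{forms} it is the whole abelianization.

The Zariski closure of $\Gamma$ thus contains the unipotent radical for every singular $h$. Two opposite radicals generate $\mathrm{SO}(W_0)$. So the Lie algebra of the image of $\Gamma$ is a nonzero ideal in the simple algebra $\mathfrak{so}(W_0)$, and the image is open.

It remains to compute the determinant. Let $\F'$ be a finite field over which all geometric discs are defined, and let $D\in U(\F')$. By the product formula \cite{Lau}, $\det(-\mathrm{Frob}\mid W)$ is the product of the local root numbers at the points of $D\setminus D^\circ$.

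Fix a disc, and let $\alpha$ be the corank of its inertia invariants. At a point of degree $d$ on it, the local representation is the restriction of a fixed tame representation to the unramified extension of degree $d$. If the fixed representation has root number $\omega$, then its restriction has root number $(-1)^{\alpha(d-1)}\omega^d$. So the disc contributes $\mathrm{sgn}^\alpha$ times a factor depending only on $\F'$. Here $\mathrm{sgn}$ is the sign of Frobenius permuting the points of $D$ on the disc.

By Chebotarev's theorem, the determinant on $\Gamma$ is the product of these characters $\mathrm{sgn}^\alpha$. By Lemma \ref{discs}(iv), some disc has $\alpha=1$. The monodromy around a general curve simply tangent to it transposes two points and fixes the others. It therefore has determinant $-1$. \hfill$\Box$

\section{The Hasse principle for zero-cycles}

\subsection{A fiber of analytic rank 1}

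\begin{proof}[Proof of Theorem \ref{rel}] By Lemmas \ref{reduce} and \ref{bsd}, it suffices to find a closed point $b\in U$, of degree prime to $\ell$, whose Frobenius fixes a point of $A$ and has 1 as a simple eigenvalue on $W$.

By Theorem \ref{orbits}(c), there is $g_0\in G$ lifting the Frobenius of $\F$ with $\det(-g_0\mid W_0)=-1$. It preserves the Haar probability measure on $A$. The points that are not full have measure less than $1/2$, and the zeros of $\nu_1$ have measure 0. So we can choose $v$ with $v$ and $g_0v$ both full and $\nu_1(v)\neq0$. The functions $\nu_1,\nu_2$ are $G$-invariant. By Theorem \ref{orbits}(b), some $g\in\Gamma^+g_0$ fixes $v$.

Let $A_\Q$ be the $\Lambda_\Q$-torsor induced by $A$. The kernel of $\Lambda_\Q\to W_0$ is built from subquotients of $H^2_c(\cB^\circ_\Fbar,\V_\Q(1))$ and of the inertia invariants at the points of $D\setminus D^\circ$. These have negative weights, and a power of $g$ acts on them as a power of Frobenius. So $g'-1$ is invertible on this kernel for all $g'\in G$ near $g$. Hence every vector $w\in W_0$ fixed by $g'$ lifts to a unique fixed point of $g'$ in $A_\Q$, which depends continuously on $(g',w)$.

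If $(g',w)$ is close to $(g,\bar v)$, this fixed point is the image of some $v_1\in A$ close to $v$. Then $g'v_1-v_1$ is a torsion element of $\Lambda$ close to 0, so it is 0. Thus every $g'$ near $g$ that fixes a vector near $\bar v$ also fixes a point of $A$.

On $\bar v^\perp\subset W_0$ we have $\det(-g)=1$. So the coset $g\,\mathrm{SO}(\bar v^\perp)$ contains $-1$, and its elements without eigenvalue 1 form a dense Zariski open set. By Theorem \ref{orbits}(c), there is $g_1\in g\Gamma$, arbitrarily close to $g$, that fixes $\bar v$ and has 1 as a simple eigenvalue on $W_0$. By \eqref{T2}, it does not have the eigenvalue 1 on $W/W_0$.

Every $g'$ close to $g_1$ is orthogonal on $W_0$ with $\det(-g')=-1$, so it has the eigenvalue 1. By continuity, this eigenvalue is simple on $W$ and has an eigenvector close to $\bar v$. By Chebotarev's theorem, we can take $g'$ to be the Frobenius of a closed point of degree congruent to 1 modulo $\ell$.
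\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{tate} Let $K=\F(C)$ have characteristic $p\geq7$, let $\ell\nmid15p$, and let $f\in\cU_\ell(K)$. Suppose that $\lambda$ satisfies \eqref{T}, as all but finitely many square classes do. Then $\CH^2(\cX)\otimes\Z_\ell\to H^4(\cX,\Z_\ell(2))$ is surjective for every smooth projective threefold $\cX\to C$ with generic fiber $X_\lambda$.
\end{theorem}

\begin{proof} The count of square classes is Lemma \ref{twists}. By the projection formula we may replace $\cX$ by a model dominating it. So we can assume that there is a morphism $\mu\colon\cX\to\PP^2\times C$, which is the double cover \eqref{k3} over a dense open subset of $C$. Choose $\cB^\circ$ over this subset, and choose $\cY$ so that $Y\to X$ extends to $\phi\colon\cY\to\cX$.

Let $\xi\in H^4(\cX,\Z_\ell(2))$. By the projective bundle formula and the vanishing of $\Br(C)$, the class $\mu_*\xi\in H^4(\PP^2\times C,\Z_\ell(2))$ is algebraic. The threefold $\cY^\circ$ is the pullback of $\mu$ to the universal line over $\cB^\circ$. So the restriction of $\pi_*\phi^*\xi$ to $\cB^\circ$ is the image of $\mu_*\xi$ under the incidence correspondence, and is algebraic. Since $T_\ell\Br(\cB)$ injects into $T_\ell\Br(\cB^\circ)$, the class $\pi_*\phi^*\xi$ is algebraic on $\cB$.

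By Theorem \ref{rel}, $\phi^*\xi$ is algebraic. Hence so is $\phi_*\phi^*\xi=45\,\xi$, and 45 is a unit in $\Z_\ell$.
\end{proof}

\begin{theorem}\label{hasse} Keep the hypotheses of Theorem \ref{tate}, and put $X=X_\lambda$. Let $(z_v)$ be a family of local zero-cycles orthogonal to the $\ell$-primary part of $\Br(X)$. Then for every $n$ there is a zero-cycle $z$ on $X$ that has the same class as $z_v$ in $H^4(X_{K_v},\mu_{\ell^n}^{\otimes2})$ for all places $v$. If $\ell=2$ and every $z_v$ has degree 1, then $X$ has a zero-cycle of degree 1.
\end{theorem}

\begin{proof} A smooth projective model $\cX$ exists by \cite{CP}. Saito and Colliot-Th\'el\`ene proved that surjectivity of $\CH^2(\cX)\otimes\Z_\ell\to H^4(\cX,\Z_\ell(2))$ implies the first assertion (\cite{Sai}, \cite[\S3]{CT}). For the second, take $n=1$. Then $z$ has odd degree, while the fiber of $X\to\PP^2$ over a $K$-point has degree 2.
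\end{proof}

\begin{remark} For fixed $f$, the number of excluded twists is at most $\dim H^1(B^\circ_{K^s},\V_\Q)$. For such a twist, the invariant classes add to the analytic rank of the fibers that the method produces. That rank is then at least 2, where the Birch and Swinnerton-Dyer conjecture is not known.
\end{remark}

\end{document}
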